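\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The $L^p$-range of the Riesz transform is not a group invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $L^p$-boundedness of the Riesz transform on a Cayley graph can depend on the generating set. The example is an explicit finitely presented metabelian group $G$. On every Cayley graph of $G$ the Riesz transform is bounded for some $p>2$, but for each $p>2$ it is unbounded for a suitable generating set with $25$ elements. The same holds for the $L^p$ gradient estimate of the heat semigroup.

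The proofs also apply to Riemannian coverings. In particular, there is a closed four-manifold with two conformal metrics, and an exponent $p>2$, such that the Riesz transform on the universal cover is bounded on $L^p$ for one metric and unbounded for the other.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Riesz transform $\nabla\Delta^{-1/2}$ relates the two standard ways of measuring first-order smoothness on a non-compact space. Let $X$ be a complete Riemannian manifold or a graph of bounded degree, and let $\Delta\ge0$ be its Laplacian. The basic problem, which goes back to Strichartz \cite{Str}, is to decide for which $p\in(1,\infty)$ one has
\begin{equation}\label{Rp}\tag{$\mathrm R_p$}
\|\nabla u\|_p\le C\|\Delta^{1/2}u\|_p,\qquad u\in\D.
\end{equation}
Here $\D$ is the space of smooth compactly supported functions, or of finitely supported functions on a graph. Since the heat semigroup is analytic, \eqref{Rp} implies the gradient estimate
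\begin{equation}\label{Gp}\tag{$\mathrm G_p$}
\|\nabla e^{-t\Delta}f\|_p\le Ct^{-1/2}\|f\|_p,\qquad t>0,\ f\in L^p(X).
\end{equation}

For $1<p\le2$, Coulhon and Duong \cite{CD} proved \eqref{Rp} under volume doubling and a heat kernel upper bound. Chen, Jiang, Li and Li \cite{CJLL} recently removed both assumptions; see Wang \cite{Wang} for graphs. For $p>2$ the answer depends on the geometry. Under doubling and a Poincar\'e inequality, Auscher, Coulhon, Duong and Hofmann \cite{ACDH} showed that \eqref{Rp} and \eqref{Gp} hold in the same open range, and Auscher and Coulhon \cite{AC} showed that this range extends beyond $2$. For recent work on general complete manifolds we refer to \cite{CDLY}.

The stability of these estimates under changes of the geometry was raised as a problem in \cite[Section 1.4]{ACDH}. Coulhon and Dungey \cite{CDun} and Jiang and Lin \cite{JL} proved stability for certain perturbations of the metric that are small at large scales. General bi-Lipschitz changes can destroy \eqref{Rp}, as the conical examples of Meyers type in \cite{JL} show. These examples have no cocompact symmetry, so they do not answer the following question.

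\begin{quote}
\emph{Does the validity of \eqref{Rp} on a Cayley graph, or on a regular covering of a closed manifold, depend only on the group?}
\end{quote}

In the two classical cases it does. For groups of polynomial growth, \eqref{Rp} holds for all $p\in(1,\infty)$, all generating sets and all metrics, by results of Alexopoulos \cite{Al} and Dungey \cite{Dun}. For non-amenable groups the same conclusion follows from the spectral gap \cite{Br} and local estimates; see \cite[Section 1.2]{ACDH}. Other features of random walks on groups point in both directions. The decay of the return probability is a group invariant \cite{PSC}, whereas the recurrence of subsets is not \cite{BR}. We know of no answer to the above question in the literature.

In this paper we answer it in the negative. Our group belongs to the family of finitely presented metabelian groups constructed by Baumslag \cite{Bau}.

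\subsection{Main results}
Let $N$ be the additive group of the ring
\[
\mathbb F_2\big[t_i,\ t_i^{-1},\ (1+t_i)^{-1}\colon 1\le i\le4\big].
\]
For $v=(x,y)\in\Z^4\times\Z^4$ put $m_v=\prod_{i=1}^4t_i^{-x_i}(1+t_i)^{y_i}$. We define
\[
G=N\rtimes\Z^8,\qquad (n,v)(n',v')=(n+m_vn',v+v'),
\]
and regard $N$ and $\Z^8$ as subgroups. The elements $m_v$ span $N$. Hence $G$ is generated by the involution $a=(1,0)$ and the standard basis $e_1,\dots,e_8$ of $\Z^8$. For $\ell\ge2$ consider the generating set
\[
S_\ell=\{a\}\cup\{\pm e_j\colon1\le j\le8\}\cup\{\pm\ell e_i\colon1\le i\le4\}.
\]
Let $p_*(X)$ be the supremum of all $p\ge2$ for which \eqref{Rp} holds on $X$, and set
\[
\nu=8-\log_281=1.66\ldots,\qquad \bar p=\frac{\nu}{\nu-1}=2.51\ldots.
\]

\begin{theorem}[Dependence on the generating set]\label{thm:graphs}
For every finite symmetric generating set $S$ of $G$, the Cayley graph satisfies $2<p_*(G,S)\le\bar p$. For every $p>2$, both \eqref{Rp} and \eqref{Gp} fail on $(G,S_\ell)$ when $\ell$ is large enough. Moreover,
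\[
\lim_{\ell\to\infty}p_*(G,S_\ell)=2 .
\]
\end{theorem}

Thus, for every $p>2$ close enough to $2$, the estimates \eqref{Rp} and \eqref{Gp} hold on one Cayley graph of $G$ and fail on another of the same degree. Our second result is the Riemannian counterpart.

\begin{theorem}[Dependence on the metric]\label{thm:manifolds}
Let $M$ be a closed connected manifold of dimension at least $3$, and let $\widehat M\to M$ be a connected regular covering with deck group $G$. For every Riemannian metric $\mathsf g$ on $M$, the lifted metric satisfies $2<p_*(\widehat M,\mathsf g)\le\bar p$. For every $p>2$ there is a metric $\mathsf g'$ on $M$, conformal to $\mathsf g$, such that \eqref{Rp} and \eqref{Gp} fail on $(\widehat M,\mathsf g')$ and $p_*(\widehat M,\mathsf g')\le p$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(1)]
\item The group $G$ is finitely presented (Lemma \ref{lem:fp}), so it is the fundamental group of a closed four-manifold. Theorem \ref{thm:manifolds} therefore applies to universal covers.
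\item The group $G$ is amenable and has exponential growth. Neither doubling nor a spectral gap is available for the proof that $p_*>2$.
\item We do not compute $p_*$, and the dependence is established only for $p$ near $2$. We do not decide whether the validity of \eqref{Rp} for \emph{all} finite $p>2$ is a group invariant.
\end{enumerate}
\end{remark}

Both theorems come from the following picture. A Fourier transform over $N$ turns $\Delta$ into a family of operators on $\Z^8$ with obstacles, much as for lamplighter groups \cite{LNW}. The obstacles obey Ledrappier's three-dot rule \cite{Led} in four independent planes. This forces their codimension to be at most $\nu<2$ at all scales, which yields a Hardy inequality and then $p_*>2$.

One of the obstacles is a product of four Sierpi\'nski gaskets. A typical horizontal slice of the gasket has dimension $1/2$, which is smaller than $\log_23-1$; see \cite{BFS} for this dimension drop. Typical slices $y=\mathrm{const}$ of the product therefore have codimension $2$, the critical value for Brownian motion. If the diffusion in $y$ is very slow, it sees essentially one slice at each scale, and $p_*$ is close to $2$.

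\subsection*{Overview}
Section \ref{sec:prelim} sets up a common framework for graphs and manifolds. In Section \ref{sec:positive} we prove that $p_*>2$ (Theorem \ref{thm:positive}). We compare the resolvent of $\Delta$ with that of a bounded difference operator, and then use the $H^\infty$-calculus and interpolation. Section \ref{sec:negative} gives two criteria for the failure of \eqref{Gp} (Theorem \ref{thm:negative}). In Section \ref{sec:applications} we deduce Theorems \ref{thm:graphs} and \ref{thm:manifolds}.

\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\eqsim B$ if also $B\lesssim A$. Unless stated otherwise, $C$ may depend on $X$ and on the exponents, but not on functions, scales or characters. The maximum norm on $\R^k$ is $|\cdot|_\infty$, and $\dist$ is the Euclidean distance. The projection $G\to\Z^8$ is $\pi(n,v)=v$.

\section{Preliminaries}\label{sec:prelim}

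From now on $X$ is a \emph{model} of $G$. By this we mean either a connected regular covering of a closed Riemannian manifold $M$ with deck group $G$, or a Cayley graph $(G,S)$ with counting measure. In the second case
\[
\Delta u(g)=\sum_{s\in S}\big(u(g)-u(gs)\big),\qquad
\nabla u\cdot\nabla w(g)=\frac12\sum_{s\in S}\big(u(gs)-u(g)\big)\big(w(gs)-w(g)\big),
\]
$|\nabla u|^2=\nabla u\cdot\nabla\bar u$, and all functions count as smooth. In both cases $G$ acts on the left, the action commutes with $\Delta$, and
\[
\Delta(uw)=u\Delta w+w\Delta u-2\nabla u\cdot\nabla w .
\]
The operator $\Delta$ is injective on $L^2(X)$, and $\D$ is a core for it in $L^p(X)$, $1<p<\infty$.

\subsection{Functional calculus and known Riesz estimates}
We use three known results. In each of them $1<p<\infty$.

First, let $A\ge0$ be an injective self-adjoint operator such that $e^{-tA}$ is contractive on $L^1$ and $L^\infty$. By Cowling's theorem \cite{Cow}, every bounded holomorphic function $\varphi$ on the right half-plane satisfies
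\begin{equation}\label{eq:calculus}
\|\varphi(A)\|_{p\to p}\le C_p\sup_{\re\lambda>0}|\varphi(\lambda)| .
\end{equation}
Second, for $u$ in the $L^p$-domain of $\Delta$,
\begin{equation}\label{eq:local}
\|\nabla u\|_p\lesssim\|\Delta^{1/2}u\|_p+\|u\|_p .
\end{equation}
This is trivial on a Cayley graph. On a covering it is Bakry's theorem \cite{Bak}, because the Ricci curvature is bounded below. Third, \eqref{Rp} holds on the standard lattice $\Z^8$; see for instance \cite{Al}.

\subsection{Finite presentation}
\begin{lemma}\label{lem:fp}
The group $G$ is finitely presented.
\end{lemma}
\begin{proof}
We use the criterion of Bieri and Strebel \cite{BS}. It suffices that, for each nonzero homomorphism $\xi\colon\Z^8\to\R$, the module $N$ is finitely generated over the monoid ring of $\{\xi\ge0\}$ or of $\{\xi\le0\}$.

Choose $i\le4$ such that $0$, $\xi(-e_i)$, $\xi(e_{4+i})$ are not all equal. After replacing $\xi$ by $-\xi$ if necessary, their minimum is attained only once. Divide the relation $m_0+m_{-e_i}+m_{e_{4+i}}=0$ by the corresponding term. This gives $1=m_v+m_{v'}$ with $\xi(v),\xi(v')>0$. By iteration, every monomial is a sum of monomials with exponents in $\{\xi\ge0\}$.
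\end{proof}

\subsection{Difference operators and harmonic coordinates}
Fix a relatively compact Borel set $F\subset X$ that meets each orbit exactly once. On a Cayley graph let $F$ consist of the identity. The sets $gF$ are called \emph{tiles}. For $h\in G$ define
\[
T_hu(gz)=u(ghz)\quad(g\in G,\ z\in F),\qquad D_h=T_h-I .
\]
Then $h\mapsto T_h$ is an isometric representation on $L^p(X)$ that commutes with the left action. Put
\[
|Du|=|D_au|+\sum_{j=1}^8|D_{e_j}u|,\qquad L=\sum_{j=1}^8D_{e_j}^*D_{e_j}.
\]
Writing $h$ as a word in the generators gives $\|D_hu\|_p\le C_h\|Du\|_p$. Under the identification $X=N\times\Z^8\times F$, the operator $L$ is the lattice Laplacian in the middle variable. Thus $L$ is bounded, it satisfies \eqref{eq:calculus}, and
\begin{equation}\label{eq:lattice}
\|D_{e_j}u\|_p\lesssim\|L^{1/2}u\|_p .
\end{equation}
Finally, let $Eu$ be the function that equals, on each tile, the mean of $u$ over that tile.

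\begin{lemma}\label{lem:differences}
For $1<p<\infty$ and locally Lipschitz $u$,
\begin{equation}\label{eq:poincare}
\|Du\|_p+\|u-Eu\|_p\lesssim\|\nabla u\|_p .
\end{equation}
If $u$ is smooth, then
\begin{equation}\label{eq:converse}
\|\nabla u\|_p\lesssim\|Du\|_p+\|\Delta u\|_p .
\end{equation}
\end{lemma}
\begin{proof}
On a Cayley graph $E=I$ and $\|Du\|_p\eqsim\|\nabla u\|_p$, so let $X$ be a manifold. For \eqref{eq:poincare}, take a bounded connected smooth domain containing $F$, $aF$ and all $e_jF$. Apply the Poincar\'e inequality on its translates and sum.

For \eqref{eq:converse}, choose $\phi\in\D$ with $\sum_{h\in G}\phi\circ h=1$, and a bounded open set $V\supset\overline F$. The function $w=\sum_h(\phi u)\circ h$ is $G$-invariant, and
\[
w-u=\sum_h(\phi\circ h)(u\circ h-u).
\]
Only finitely many terms are nonzero on $V$. On the tile $gF$ we have $u\circ h-u=D_{g^{-1}hg}u$. Interior elliptic estimates for the functions $u\circ h-u$ therefore give a finite set $H\subset G$ and a bounded set $V'\supset V$, both independent of $u$, with
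\[
\|w-u\|_{W^{2,p}(V)}\lesssim B:=\|\Delta u\|_{L^p(V')}+\sum_{h\in H}\|D_hu\|_{L^p(V')} .
\]
Since $w$ descends to the closed connected manifold $M$, we have $\|\nabla w\|_{L^p(F)}\lesssim\|\Delta w\|_{L^p(F)}\lesssim B$. Hence $\|\nabla u\|_{L^p(F)}\lesssim B$. Apply this to each $u\circ g$ and sum the $p$-th powers.
\end{proof}

There is a smooth map $\Phi\colon X\to\R^8$ with
\[
\Delta\Phi=0,\qquad\Phi(gz)=\pi(g)+\Phi(z).
\]
On a Cayley graph take $\Phi=\pi$. On a covering, integrate the harmonic one-forms on $M$ whose periods are the components of $\pi$. The functions $\gamma_{ij}=\nabla\Phi_i\cdot\nabla\Phi_j$ are $G$-invariant. Their means over $F$ form a positive definite matrix $\Gamma$, the \emph{Albanese matrix} of $X$ (cf.\ \cite{KS}). By the chain rule, or by Taylor's formula on a graph, smooth functions $\psi$ on $\R^8$ satisfy
\begin{equation}\label{eq:chain}
|\nabla(\psi\circ\Phi)|\lesssim\|\partial\psi\|_\infty,\qquad
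\Delta(\psi\circ\Phi)=-\sum_{i,j}\gamma_{ij}\,(\partial_i\partial_j\psi)\circ\Phi+O(\|\partial^3\psi\|_\infty).
\end{equation}

\subsection{Characters of $N$}\label{sec:characters}
Let $\chi\colon N\to\{\pm1\}$ be a character. A function $u$ on $X$ is \emph{$\chi$-equivariant} if $u(nz)=\chi(n)u(z)$ for all $n\in N$. We measure such functions in the norm $\|\cdot\|_{p,Y}$ of $L^p(Y)$, where
\[
Y=\bigcup_{v\in\Z^8}vF
\]
is a fundamental domain for $N$. Let $\D_\chi$ consist of the smooth $\chi$-equivariant functions whose support is compact modulo $N$. Products of two $\chi$-equivariant functions descend to $N\backslash X$, so integration by parts over $Y$ is valid for them. Also, \eqref{eq:poincare} holds for $\chi$-equivariant functions in the norm $\|\cdot\|_{p,Y}$, uniformly in $\chi$. Indeed, one sums the same local inequality over $\Z^8$ instead of $G$.

For $u\in\D$ put $u_\chi=\sum_{n\in N}\chi(n)\,u\circ n\in\D_\chi$. Plancherel's theorem gives
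\begin{equation}\label{eq:plancherel}
\|u\|_2^2=\int_{\widehat N}\|u_\chi\|_{2,Y}^2\,d\chi .
\end{equation}
This transform commutes with $\Delta$ on $\D$. Its extension to $L^2(X)$ commutes with the operators $D_h$ and with continuous functions of $L$.

The \emph{obstacle} of $\chi$ is the set
\[
K=K_\chi=\{v\in\Z^8\colon\chi(m_v)=-1\}.
\]
Since $va=(m_v,v)$, every $\chi$-equivariant $u$ satisfies
\begin{equation}\label{eq:Da}
D_au(vz)=-2\,\one_K(v)\,u(vz),\qquad v\in\Z^8,\ z\in F .
\end{equation}
Define a $\chi$-equivariant sign by $\sigma((n,v)z)=\chi(n)$ for $z\in F$. Multiplication by $\sigma$ commutes with $L$. Away from the obstacle it also commutes with $\Delta$.

\begin{lemma}\label{lem:sign}
There is $r_0\ge1$, independent of $\chi$, with the following property. If $w$ is smooth and supported in $\{\dist(\Phi,K)\ge r_0\}$, then $\sigma w$ is smooth and $\Delta(\sigma w)=\sigma\Delta w$.
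\end{lemma}
\begin{proof}
Let $z\in gF$, where $g=(n,v)$. The closed unit ball around $z$ is covered by tiles $ghF$, with $h=(n',v')$ in a fixed finite set. On $ghF$ we have $\sigma=\chi(n)\chi(m_vn')$. Write each $n'$ as a finite sum of monomials $m_\omega$. If $\dist(\Phi(z),K)$ is large, none of the points $v+\omega$ lies in $K$, and so $\chi(m_vn')=1$. Thus $\sigma$ is constant on the closed unit ball around every point of the support of $w$.
\end{proof}

\section{Boundedness of the Riesz transform for $p$ close to $2$}\label{sec:positive}

In this section we prove the positive half of the main results.

\begin{theorem}\label{thm:positive}
For every model $X$ of $G$ there is $\eta>0$ such that \eqref{Rp} holds for $2\le p<2+2\eta$.
\end{theorem}

The proof has three parts. Section \ref{sec:hardy} contains a Hardy inequality that is uniform over all obstacles. In Section \ref{sec:resolvent} we use it to compare the resolvents of $\Delta$ and $L$ on $L^2$. In Section \ref{sec:proofpositive} we pass to $L^p$.

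\subsection{A uniform Hardy inequality}\label{sec:hardy}
We first show that obstacles are thick near each of their points.

\begin{lemma}\label{lem:count}
Let $K$ be an obstacle, $v\in K$, and let $k\ge0$ and $l\ge1$ be integers. Then $K\cap(v+2^k\Z^8)$ contains at least $81^l$ points $v'$ with $|v'-v|_\infty\le2^k(2^l-1)$.
\end{lemma}
\begin{proof}
Fix $i\le4$ and put $\alpha=-e_i$, $\beta=e_{4+i}$. In characteristic $2$ we have $1+t_i^{2^k}+(1+t_i)^{2^k}=0$. Hence every lattice translate of $2^k\{0,\alpha,\beta\}$ contains an even number of points of $K$. Three translates contain $v$. It follows that each of the sets
\[
\{\alpha,\beta\},\qquad\{-\alpha,\beta-\alpha\},\qquad\{-\beta,\alpha-\beta\}
\]
contains some $\omega$ with $v+2^k\omega\in K$. These vectors are nonzero modulo $2$, and no residue class modulo $2$ meets all three sets. Counting also $\omega=0$, we find three points $v+2^k\omega\in K$ whose offsets $\omega$ lie in $\Z\alpha+\Z\beta$, satisfy $|\omega|_\infty\le1$, and are distinct modulo $2$.

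Apply this successively for $i=1,\dots,4$ to all points obtained so far. We get $81$ points $v+2^k\omega\in K$ with $|\omega|_\infty\le1$ that are distinct modulo $2^{k+1}$. Now repeat the construction from each of them with $k+1,\dots,k+l-1$ in place of $k$. Two branches that separate at scale $2^j$ remain distinct modulo $2^{j+1}$, so all $81^l$ resulting points are different.
\end{proof}

Put $\delta=1+\dist(\Phi,K)$, with $\delta=\infty$ if $K$ is empty. This is an $N$-invariant function on $X$.

\begin{proposition}[Hardy inequality]\label{prop:hardy}
Let $2\le p<\infty$. For every character $\chi$ and every $\chi$-equivariant measurable $u$,
\[
\|u/\delta\|_{p,Y}\lesssim\|Du\|_{p,Y}.
\]
\end{proposition}

Hardy inequalities for uniformly thick sets are classical \cite{Lew}. We follow the pointwise method of Haj\l asz \cite{Haj} and of Kinnunen and Martio \cite{KM}.

\begin{proof}
We may assume $K\ne\emptyset$. Let $q=7/4$, so that $2^{8-q}<81$. For $u\colon\Z^8\to\mathbb C$ put
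\[
f=\one_K|u|+\sum_j|u(\cdot+e_j)-u| .
\]
Let $\mathcal M$ be the uncentered maximal operator over lattice cubes. We claim that
\begin{equation}\label{eq:pointwise}
|u(v)|\lesssim(1+\dist(v,K))\,\big(\mathcal M(f^q)(v)\big)^{1/q}.
\end{equation}
The proposition follows from \eqref{eq:pointwise}, \eqref{eq:Da} and the maximal theorem in $\ell^{p/q}$, applied to $v\mapsto u(vz)$ for each $z\in F$.

Fix $l$ with $3^8(2^{8-q}/81)^l\le2^{-q}$, and let $\Lambda=2^l$. Write $Q(v',r)$ for the lattice cube with center $v'$ and radius $r$ in the maximum norm. Let $k$ be minimal with $\Lambda^k\ge1+\dist(v,K)$, and let $v_k\in K$ be a point nearest to $v$. We choose $v_{k-1},\dots,v_0\in K$ recursively, and write
\[
Q_j=Q(v_j,\Lambda^j),\qquad A_j=\Lambda^j\Big(\Lambda^{-8j}\sum_{Q_j}f^q\Big)^{1/q}.
\]
Given $v_j$, Lemma \ref{lem:count} provides $81^l$ points $v'\in K\cap(v_j+\Lambda^{j-1}\Z^8)$ with $Q(v',\Lambda^{j-1})\subset Q_j$. These cubes have overlap at most $3^8$. So one of the points, which we call $v_{j-1}$, satisfies $\sum_{Q_{j-1}}f^q\le3^8\,81^{-l}\sum_{Q_j}f^q$. By the choice of $l$, we have $A_{j-1}\le A_j/2$.

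Let $u_Q$ be the mean of $u$ over $Q$. The lattice Poincar\'e inequality gives $|u_{Q_j}-u_{Q_{j-1}}|\lesssim A_j$. Since $|u(v_0)|\le f(v_0)$, we also have $|u_{Q_0}|\lesssim A_0$. As $v\in Q_k$, it follows that
\[
|u_{Q_k}|\lesssim\sum_{j=0}^kA_j\le2A_k\lesssim\Lambda^k\big(\mathcal M(f^q)(v)\big)^{1/q}.
\]
Finally, the Poincar\'e inequality along geometrically shrinking cubes containing $v$ gives $|u(v)-u_{Q_k}|\lesssim\Lambda^k\mathcal Mf(v)$. This proves \eqref{eq:pointwise}.
\end{proof}

\subsection{Resolvent estimates}\label{sec:resolvent}
With $\eta=0$, the next estimates would follow directly from \eqref{eq:poincare}. The Hardy inequality improves the exponent.

\begin{proposition}\label{prop:resolvent}
There is $\eta\in(0,1)$ such that, for all $r,R>0$,
\begin{align}
\|D_a(1+R^2\Delta)^{-1}\|_{2\to2}&\lesssim\min\{1,R^{-1-\eta}\},\label{eq:res1}\\
\|r^2L(1+r^2L)^{-1}(1+R^2\Delta)^{-1}\|_{2\to2}&\lesssim\min\{1,(r/R)^{1+\eta}\}.\label{eq:res2}
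\end{align}
\end{proposition}
\begin{proof}
Fix a character $\chi$, a function $u\in\D_\chi$, and $R\ge1$. Write $\|\cdot\|=\|\cdot\|_{2,Y}$, and put
\[
f=u+R^2\Delta u,\qquad B=R^{-1-\eta}\|f\|,\qquad\varrho=\min\{\delta,R\}.
\]

\noindent\emph{Step 1: a weighted energy estimate.}
We show that for sufficiently small $\eta$, depending only on $X$,
\begin{equation}\label{eq:weighted}
\|\varrho^{-1-\eta}u\|+\|\varrho^{-\eta}|\nabla u|\|\lesssim B .
\end{equation}
Let $w=\varrho^{-\eta}$. Since $\varrho\ge1$ and $|\nabla\varrho|\lesssim1$, we have $|\nabla w|\le C\eta w/\varrho$, with $C$ independent of $\eta\in(0,1)$. Moreover,
\[
\|\nabla(wu)\|^2\le\re\langle\Delta u,w^2u\rangle+\|u|\nabla w|\|^2 .
\]
On a manifold this is an identity. On a graph it follows by summing over the edges the identity
\[
|w_1u_1-w_2u_2|^2=\re\big[(u_1-u_2)\overline{(w_1^2u_1-w_2^2u_2)}\big]+(w_1-w_2)^2\re(u_1\bar u_2).
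\]
Using Proposition \ref{prop:hardy}, \eqref{eq:poincare} and $\varrho w\le R^{1-\eta}$, we obtain
\begin{align*}
\|wu/\varrho\|^2&\lesssim\|\nabla(wu)\|^2+R^{-2}\|wu\|^2\\
&\le R^{-2}|\langle f,w^2u\rangle|+C\eta^2\|wu/\varrho\|^2
\le B\|wu/\varrho\|+C\eta^2\|wu/\varrho\|^2 .
\end{align*}
For small $\eta$ the last term is absorbed, which gives $\|wu/\varrho\|+\|\nabla(wu)\|\lesssim B$. The product rule now yields \eqref{eq:weighted}. Since $\varrho\lesssim1$ on the tiles $vF$ with $v\in K$, it follows from \eqref{eq:Da} that
\begin{equation}\label{eq:fiber1}
\|D_au\|\lesssim B .
\end{equation}

\noindent\emph{Step 2: the trivial character.}
Let $\theta$ be smooth, $N$-invariant and compactly supported modulo $N$. Since $G/N$ is abelian, $T_{e_j}\theta=\theta\circ e_j$. On such functions $D_{e_j}$ therefore preserves smoothness and commutes with $\Delta$. By \eqref{eq:poincare},
\[
\|D_{e_j}^*D_{e_j}\theta\|^2=\|D_{e_j}D_{e_j}\theta\|^2\lesssim\|\nabla D_{e_j}\theta\|^2=\langle\Delta\theta,D_{e_j}^*D_{e_j}\theta\rangle .
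\]
Consequently,
\begin{equation}\label{eq:periodic}
\|L\theta\|\lesssim\|\Delta\theta\| .
\end{equation}

\noindent\emph{Step 3: cutting off the obstacle.}
Let $r_0\le r\le R$. Choose a smooth $\psi\colon\R^8\to[0,1]$ with $\|\partial^k\psi\|_\infty\lesssim r^{-k}$ for $k\le3$, such that $\psi=0$ where $\dist(\cdot,K)\le r$ and $\psi=1$ where $\dist(\cdot,K)\ge3r$. Put $\zeta=\psi\circ\Phi$. By \eqref{eq:chain}, $|\nabla\zeta|\lesssim r^{-1}$ and $|\Delta\zeta|\lesssim r^{-2}$. On the supports of $1-\zeta$, $|\nabla\zeta|$ and $\Delta\zeta$ we have $\varrho\lesssim r$. Also $\|\Delta u\|\le R^{-2}\|f\|\le r^{\eta-1}B$. Hence \eqref{eq:weighted} gives
\[
\|(1-\zeta)u\|\lesssim r^{1+\eta}B,\qquad\|\Delta(\zeta u)\|\lesssim r^{\eta-1}B .
\]
By Lemma \ref{lem:sign}, we may apply \eqref{eq:periodic} to $\theta=\sigma\zeta u$, and we get $\|L(\zeta u)\|\lesssim\|\Delta(\zeta u)\|$. Therefore
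\begin{equation}\label{eq:fiber2}
\|r^2L(1+r^2L)^{-1}u\|\le\|(1-\zeta)u\|+r^2\|L(\zeta u)\|\lesssim r^{1+\eta}B .
\end{equation}

\noindent\emph{Step 4: conclusion.}
Square \eqref{eq:fiber1} and \eqref{eq:fiber2} and integrate over $\chi$, using \eqref{eq:plancherel}. Since $\D$ is a core, this proves \eqref{eq:res1} for $R\ge1$ and \eqref{eq:res2} for $r_0\le r\le R$. The bounds by a constant are trivial, so only \eqref{eq:res2} with $r<\min\{r_0,R\}$ remains. If $R\le r_0$, its left-hand side is at most $r^2\|L\|$, which suffices. If $R>r_0$, the boundedness of $L$ shows that it is at most $Cr^2$ times its value at $r=r_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:positive}}\label{sec:proofpositive}
\begin{proof}
Let $\eta$ be as in Proposition \ref{prop:resolvent} and let $2\le p<2+2\eta$. Choose $s\in(1,1+\eta)$ with $p<2s$.

\medskip
\noindent\emph{Step 1: fractional powers on $L^2$.}
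For $j\in\Z$, let $P_j$ and $P_j'$ be the spectral projections of $L$ and $\Delta$ for the interval $(4^{-j-1},4^{-j}]$. Taking $r=2^j$ and $R=2^k$ in \eqref{eq:res2} gives $\|P_jP_k'\|\lesssim\min\{1,2^{(j-k)(1+\eta)}\}$. Thus
\[
2^{-js}\|P_ju\|_2\lesssim\sum_k\min\big\{2^{(k-j)s},2^{(j-k)(1+\eta-s)}\big\}\,2^{-ks}\|P_k'u\|_2 .
\]
Young's convolution inequality yields
\begin{equation}\label{eq:fractional}
\|L^{s/2}u\|_2\lesssim\|\Delta^{s/2}u\|_2 .
\end{equation}

\noindent\emph{Step 2: interpolation.}
For $\eps>0$ consider the analytic family $(\eps+L)^z(\eps+\Delta)^{-z}$ on the strip $0\le\re z\le s/2$. By \eqref{eq:fractional}, it is uniformly bounded on $L^2$ when $\re z=s/2$. By \eqref{eq:calculus}, its norm on $L^q$ at $z=i\tau$ is at most $C_qe^{\pi|\tau|}$ for $1<q<\infty$. Both bounds are independent of $\eps$. Choose $q\in[2,\infty)$ with
\[
\frac1p=\frac1{2s}+\Big(1-\frac1s\Big)\frac1q .
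\]
Stein's interpolation theorem \cite{St} bounds the operator at $z=1/2$ on $L^p$, uniformly in $\eps$.

Let $u$ belong to the domain of $\Delta$ in both $L^2$ and $L^p$. On the right half-plane, $|(\eps+\lambda)^{1/2}-\lambda^{1/2}|\le\eps^{1/2}$. By \eqref{eq:calculus} we may therefore let $\eps\to0$. Together with \eqref{eq:lattice}, this gives
\[
\|D_{e_j}u\|_p\lesssim\|L^{1/2}u\|_p\lesssim\|\Delta^{1/2}u\|_p .
\]

\noindent\emph{Step 3: the generator $a$.}
Interpolating \eqref{eq:res1} with the trivial bound on $L^\infty$, we get
\[
\|D_a(1+R^2\Delta)^{-1}\|_{p\to p}\lesssim\min\{1,R^{-2(1+\eta)/p}\}.
\]
This is integrable over $R\in(0,\infty)$. Since $u=\frac2\pi\int_0^\infty(1+R^2\Delta)^{-1}\Delta^{1/2}u\,dR$ in $L^2$, we obtain $\|D_au\|_p\lesssim\|\Delta^{1/2}u\|_p$. Combined with Step 2, this shows that
\begin{equation}\label{eq:coarse}
\|Du\|_p\lesssim\|\Delta^{1/2}u\|_p .
\end{equation}

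\noindent\emph{Step 4: the full gradient.}
For $u\in\D$ write $u=u_0+u_1$, where $u_0=(1+\Delta)^{-1}u$ and $u_1=\Delta u_0$. Apply \eqref{eq:converse} and \eqref{eq:coarse} to $u_0$, and \eqref{eq:local} to $u_1$. By \eqref{eq:calculus},
\[
\|\nabla u\|_p\lesssim\|\Delta^{1/2}u_0\|_p+\|u_1\|_p+\|\Delta^{1/2}u_1\|_p\lesssim\|\Delta^{1/2}u\|_p .\qedhere
\]
\end{proof}

\section{Failure of the gradient estimate}\label{sec:negative}

We now turn to the negative half. Let $\Gamma^x$ and $\Gamma^y$ be the diagonal $4\times4$ blocks of the Albanese matrix for the splitting $\R^8=\R^4_x\times\R^4_y$.

\begin{theorem}\label{thm:negative}
\begin{enumerate}[(i)]
\item If $p>\bar p$, then \eqref{Gp} fails on every model of $G$.
\item For every $p>2$ and $\kappa\ge1$ there is $\eps=\eps(p,\kappa)>0$ such that \eqref{Gp} fails on every model of $G$ satisfying, for some $\lambda>0$,
\begin{equation}\label{eq:anisotropy}
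\lambda I\le\Gamma^x\le\kappa\lambda I,\qquad\Gamma^y\le\eps\lambda I .
\end{equation}
\end{enumerate}
\end{theorem}

In Section \ref{sec:limit} we show that \eqref{Gp} implies an integrability property for a Dirichlet problem in $\R^8$. In Section \ref{sec:proofnegative} we show that this property fails.

\subsection{The scaling limit}\label{sec:limit}
Expand $n\in N$ as a formal Laurent series in $t_1,\dots,t_4$, using $(1+t_i)^{-1}=\sum_{k\ge0}t_i^k$. Let $\chi(n)=-1$ if the constant term is $1$, and $\chi(n)=1$ otherwise. This character is fixed for the rest of the section.

The constant term of $m_{(x,y)}$ is $\prod_i\binom{y_i}{x_i}$ modulo $2$, where the binomial coefficient is zero for $x_i<0$. For integers $\alpha,\beta\ge0$, write $\alpha\preceq\beta$ if each binary digit of $\alpha$ is at most the corresponding digit of $\beta$. By Lucas' theorem, if all $y_i\ge0$, then
\begin{equation}\label{eq:lucas}
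(x,y)\in K\quad\Longleftrightarrow\quad x_i\ge0\text{ and }x_i\preceq y_i\text{ for }i=1,\dots,4 .
\end{equation}
Squaring preserves the constant term in characteristic $2$, so $2K\subset K$. Hence the sets $2^{-k}K$ increase with $k$. Put
\[
K_\infty=\overline{\bigcup_{k\ge0}2^{-k}K},\qquad\Omega=\R^8\setminus K_\infty,\qquad\delta_\infty=\dist(\cdot,K_\infty).
\]
Fix $f\in C_c^\infty(\R^8)$ with $f\ge0$ everywhere and $f>0$ on $[0,1]^8$.

\begin{proposition}\label{prop:limit}
Suppose that \eqref{Gp} holds on $X$ for some $p\in(2,\infty)$. Then there is a nonnegative $U\in H^1_0(\Omega)\cap C^\infty(\Omega)$ such that
\begin{equation}\label{eq:limit}
U-\Div(\Gamma\nabla U)=f\ \text{ in }\Omega,\qquad U/\delta_\infty\in L^2(\Omega)\cap L^p(\Omega).
\end{equation}
Moreover, $U>0$ on $\Omega\cap[0,1]^8$.
\end{proposition}
\begin{proof}
Let $R$ run through the powers of $2$, put $J_R=(1+R^2\Delta)^{-1}$, and let $q\in\{2,p\}$.

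\medskip
\noindent\emph{Step 1: transference.}
The estimate $(\mathrm G_2)$ always holds. By \eqref{eq:poincare} and the formula $J_R=\int_0^\infty e^{-t}e^{-tR^2\Delta}\,dt$, the operators
\[
J_R,\qquad R\,D_aJ_R,\qquad R\,D_{e_j}J_R,\qquad R\,(I-E)J_R
\]
are bounded on $L^q(X)$, uniformly in $R$. Let $T$ be one of them. The resolvent has a nonnegative $G$-invariant kernel of mass at most one, so $T$ also acts on bounded functions. We claim that every bounded $\chi$-equivariant function $w$ satisfies
\begin{equation}\label{eq:transfer}
\|Tw\|_{q,Y}\le\|T\|_{q\to q}\|w\|_{q,Y}.
\end{equation}
This is a simple instance of transference \cite{CW}. Write $N$ as an increasing union of finite subgroups $N_j$, and let $w_j=w\one_{N_jY}$. The function $|Tw_j|$ is $N_j$-invariant, so
\[
|N_j|\,\|Tw_j\|_{q,Y}^q\le\|Tw_j\|_q^q\le\|T\|_{q\to q}^q\,|N_j|\,\|w\|_{q,Y}^q .
\]
By dominated convergence $Tw_j\to Tw$ pointwise. Fatou's lemma gives \eqref{eq:transfer}.

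\medskip
\noindent\emph{Step 2: compactness.}
Define $f_R((n,v)z)=\chi(n)f(v/R)$ for $z\in F$, and let $u_R=J_Rf_R$. Then $|u_R|\le\|f\|_\infty$. By Step 1 and Proposition \ref{prop:hardy},
\begin{equation}\label{eq:bounds}
\|u_R\|_{q,Y}+R\big(\|Du_R\|_{q,Y}+\|u_R-Eu_R\|_{q,Y}+\|u_R/\delta\|_{q,Y}\big)\lesssim R^{8/q}.
\end{equation}
For $\xi\in\R^8$ let $v=\lfloor R\xi\rfloor$. Define $U_R(\xi)$ as the mean of $u_R$ over $vF$, and put $\delta_R(\xi)=R^{-1}(1+\dist(v,K))$. By \eqref{eq:bounds}, the functions
\[
U_R,\qquad R\big(U_R(\cdot+e_j/R)-U_R\big),\qquad U_R/\delta_R
\]
are bounded in $L^q(\R^8)$. Along a subsequence, $U_R$ converges weakly in $L^2$ to a real-valued $U\in H^1(\R^8)$. Since $\delta_R\to\delta_\infty$ locally uniformly, $U/\delta_\infty\in L^q(\Omega)$. The case $q=2$ implies $U|_\Omega\in H^1_0(\Omega)$, by cutting off at distance $r$ from $K_\infty$ and letting $r\to0$.

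\medskip
\noindent\emph{Step 3: the equation.}
Let $\varphi\in C_c^\infty(\Omega)$ and $\varphi_R=\varphi(\Phi/R)$. Since $R^{-1}K\subset K_\infty$, Lemma \ref{lem:sign} applies to $\varphi_R$ for large $R$. Test the equation $(1+R^2\Delta)u_R=f_R$ with $\sigma\varphi_R\in\D_\chi$. As $\sigma=1$ on $Y$, we obtain
\[
\int_Yu_R\,(\varphi_R+R^2\Delta\varphi_R)=\int_Yf_R\,\varphi_R .
\]
Only $O(R^8)$ tiles contribute. On $vF$, formula \eqref{eq:chain} gives
\[
\varphi_R+R^2\Delta\varphi_R=\varphi(v/R)-\sum_{i,j}\gamma_{ij}\,\partial_i\partial_j\varphi(v/R)+O(R^{-1}).
\]
By \eqref{eq:bounds} with $q=2$, replacing $u_R$ by $Eu_R$ changes the left-hand integral by $O(R^7)$. After this replacement $\gamma_{ij}$ averages to $\Gamma_{ij}$ on each tile. Dividing by $R^8|F|$ and passing to the limit, we get
\[
\int U\big(\varphi-\Div(\Gamma\nabla\varphi)\big)=\int f\varphi .
\]
Thus \eqref{eq:limit} holds, and $U$ is smooth in $\Omega$. Testing with the negative part of $U$ shows that $U\ge0$. At a zero of $U$ in $\Omega$ the Hessian is nonnegative, so the equation forces $f\le0$ there. Hence $U>0$ on $\Omega\cap[0,1]^8$.
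\end{proof}

\subsection{Proof of Theorem \ref{thm:negative}}\label{sec:proofnegative}
In both parts we assume \eqref{Gp}, take $U$ from Proposition \ref{prop:limit}, and derive a contradiction.

\begin{proof}[Proof of Theorem \ref{thm:negative}(i)]
By \eqref{eq:lucas}, inside $(0,1)^8$ the set $K_\infty$ is a product of four Sierpi\'nski gaskets. This product is Ahlfors regular of dimension $4\log_23=8-\nu$. Fix a ball $B$ centered on $K_\infty$ with closure in $(0,1)^8$. For small $r$, the set $\{\delta_\infty<r\}$ meets both $B$ and $\frac12B$ in measure comparable to $r^\nu$.

Let $\psi_r$ be a smooth cutoff that vanishes on $\{\delta_\infty\le r\}$, equals $1$ on $\{\delta_\infty\ge3r\}$, and satisfies $|\partial^k\psi_r|\lesssim r^{-k}$. Test \eqref{eq:limit} with $\psi_r\varphi$, where $\varphi\in C_c^\infty(B)$, and move both derivatives to the test function. The terms containing derivatives of $\psi_r$ are bounded by
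\[
Cr^{-2}\int_{B\cap\{r\le\delta_\infty\le3r\}}U\lesssim r^{-1+\nu(1-1/p)}\|U/\delta_\infty\|_{L^p(\Omega)} .
\]
This tends to zero because $p>\bar p$. Hence the equation holds in all of $B$, and $U$ extends to a smooth nonnegative function there. Since $f>0$ on $B$, this extension has no zeros, by the argument at the end of the previous proof. But then $\int_{\frac12B}(U/\delta_\infty)^2\gtrsim r^{\nu-2}$ for all small $r$. As $\nu<2$, this contradicts \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}(ii)]
We construct many disjoint boxes near $K_\infty$ on which $U$ is not too small.

\medskip
\noindent\emph{Step 1: choice of constants.}
Choose $c_0\in(0,1)$ and $A\ge1$, depending only on $\kappa$, as follows. Consider any Brownian motion in $\R^4$ that starts in $[0,1]^4$ and whose covariance at time $1$ lies between $I$ and $\kappa I$. We require that:
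\begin{itemize}
\item it lies in $[\frac58,\frac78]^4$ at time $1$ with probability at least $4c_0$;
\item its displacement in the maximum norm exceeds $A$ before time $1$ with probability at most $c_0$.
\end{itemize}
Next choose an integer $b\ge1$ so large that $\Lambda=4^{b+1}$ satisfies
\begin{equation}\label{eq:b}
c_0^p\,\Lambda^{p-2}>\big(8(b+1)\big)^4 .
\end{equation}
Then choose an integer $J\ge2$ with
\begin{equation}\label{eq:J}
64\kappa(2A+2)^4\Lambda^2\,16^{-J}\le c_0 .
\end{equation}
Finally put $\tau=\frac12\Lambda^{-J-1}$, $\eps=c_0\tau^2/16$ and $r_k=\Lambda^{-k}$. All these numbers depend only on $p$ and $\kappa$. Assume \eqref{eq:anisotropy}.

\medskip
\noindent\emph{Step 2: thin slices of $K_\infty$.}
Let $\mathcal A$ be the set of integers in $[0,\Lambda/2)$ with exactly $b$ binary digits equal to $1$. Let $\mathcal C$ be the compact set of points $\xi=(x,y)$ of the form
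\[
x_i=\sum_{j\ge1}\alpha_{ij}r_j,\qquad y_i=\sum_{j\ge1}\beta_{ij}r_j,\qquad\beta_{ij}\in\mathcal A,\quad\alpha_{ij}\preceq\beta_{ij}.
\]
Denote by $\xi^{(k)}=(x^{(k)},y^{(k)})$ the truncation after $k$ digits. By \eqref{eq:lucas}, $\mathcal C\subset K_\infty$. We have $|\mathcal A|=\binom{2b+1}{b}\ge4^b/(b+1)$, and each $\beta\in\mathcal A$ admits $2^b$ values of $\alpha$. Therefore
\begin{equation}\label{eq:number}
\#\{\xi^{(k)}\colon\xi\in\mathcal C\}\ge\Big(\frac{\Lambda^6}{(8(b+1))^4}\Big)^k .
\end{equation}

Fix $\xi=(x,y)\in\mathcal C$. For $n\ge1$ let $Z_n\subset\R^4$ be the union of the cubes
\[
\Big(\sum_{j=1}^n\alpha'_{ij}r_j\Big)_{i=1}^4+[0,r_n]^4,\qquad\alpha'_{ij}\preceq\beta_{ij}.
\]
We claim that
\begin{equation}\label{eq:slab}
(x',y')\in K_\infty,\quad|y'-y|_\infty<r_{n+1}\quad\Longrightarrow\quad x'\in Z_n .
\end{equation}
Since $1\le\beta_{ij}<\Lambda/2$, we have $r_{n+1}\le y_i-y_i^{(n)}\le r_n/2$. Hence $y_i'\in(y_i^{(n)},y_i^{(n)}+r_n)$, and $y'$ has the same first $n$ digits in base $\Lambda$ as $y$. For points of $\bigcup_l2^{-l}K$ the claim now follows from \eqref{eq:lucas}. It extends to $K_\infty$ because $Z_n$ is closed and the condition on $y'$ is open.

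For $k\ge0$ define the box
\[
B_k(\xi)=\big(x^{(k)}+r_k[\tfrac58,\tfrac78]^4\big)\times\{y'\colon|y'-y|_\infty\le\tau r_k\}.
\]
It lies in the interior of $\xi^{(k)}+[0,r_k]^8$. If $n\ge k+1$, all coordinates of points of $Z_n$ belong to $r_k\Z+[0,r_k/2]$. Thus
\begin{equation}\label{eq:gap}
\dist\big(x^{(k)}+r_k[\tfrac58,\tfrac78]^4,Z_n\big)\ge r_k/8,\qquad n\ge k+1 .
\end{equation}
Since $\tau r_k<r_{k+J+1}$, it follows from \eqref{eq:slab} and \eqref{eq:gap} that $B_k(\xi)\subset\Omega$.

\medskip
\noindent\emph{Step 3: passing from one scale to the next.}
We show that
\begin{equation}\label{eq:step}
\min_{B_{k+1}(\xi)}U\ge c_0\,e^{-r_k^2/(2\lambda)}\min_{B_k(\xi)}U .
\end{equation}
Let $W=(W^x,W^y)$ be a Brownian motion with covariance $t\Gamma/\lambda$, started at a point of $B_{k+1}(\xi)$. Consider the following events on the time interval $[0,r_k^2]$:
\begin{enumerate}[(a)]
\item the endpoint of $W^x$ lies in $x^{(k)}+r_k[\frac58,\frac78]^4$;
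\item $|W^x_t-W^x_0|_\infty\le Ar_k$ throughout;
\item $|W^y_t-W^y_0|_\infty\le\tau r_k/2$ throughout;
\item $W^x$ avoids every cube of $Z_{k+J}$ that meets $W^x_0+[-Ar_k,Ar_k]^4$.
\end{enumerate}
By scaling and Step 1, (a) has probability at least $4c_0$, and (b) fails with probability at most $c_0$. By Doob's inequality in each of the four coordinates, (c) fails with probability at most $16\eps/\tau^2=c_0$.

To estimate (d), note that $W^x_0+[-Ar_k,Ar_k]^4$ meets at most $(2A+2)^4$ cubes of the grid $r_k\Z^4$. Each of them contains at most $2^{4bJ}=(\Lambda^2/16)^J$ cubes of $Z_{k+J}$. Each cube of $Z_{k+J}$ lies in a concentric ball of radius $r_{k+J}$. By \eqref{eq:gap}, its center is at distance at least $r_{k+1}/8$ from $W_0^x$.

A standard Brownian motion in $\R^4$ ever hits a ball of radius $\rho$, whose center is at distance $\rho'$ from the starting point, with probability at most $(\rho/\rho')^2$. After a linear change of variables, we see that $W^x$ hits a given cube with probability at most
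\[
\kappa\,(8r_{k+J}/r_{k+1})^2=64\kappa\Lambda^{2-2J}.
\]
By \eqref{eq:J}, the event (d) fails with probability at most $c_0$.

Hence (a)--(d) occur together with probability at least $c_0$. On this event $|W_t^y-y|_\infty\le\tau r_k<r_{k+J+1}$ and $W_t^x\notin Z_{k+J}$ throughout. By \eqref{eq:slab} the path stays in $\Omega$, and it ends in $B_k(\xi)$. By \eqref{eq:limit} and It\^o's formula, $e^{-t/(2\lambda)}U(W_t)$ is a nonnegative local supermartingale until $W$ leaves $\Omega$. Optional stopping and Fatou's lemma give \eqref{eq:step}.

\medskip
\noindent\emph{Step 4: summation.}
The union of the boxes $B_0(\xi)$, $\xi\in\mathcal C$, is a compact subset of $\Omega\cap[0,1]^8$. So $U$ has a positive minimum on it. Since $\sum_kr_k^2<\infty$, iterating \eqref{eq:step} gives $U\gtrsim c_0^k$ on $B_k(\xi)$, uniformly in $k$ and $\xi$. Also $\delta_\infty\lesssim r_k$ on $B_k(\xi)$, and $|B_k(\xi)|\eqsim r_k^8$.

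Boxes with different truncations $\xi^{(k)}$ are disjoint. Choosing one box for each truncation and using \eqref{eq:number}, we find
\[
\int_\Omega(U/\delta_\infty)^p\gtrsim\Big(\frac{\Lambda^6}{(8(b+1))^4}\Big)^kc_0^{pk}\,r_k^{8-p}
=\Big(\frac{c_0^p\,\Lambda^{p-2}}{(8(b+1))^4}\Big)^k .
\]
By \eqref{eq:b}, the right-hand side tends to infinity with $k$. This contradicts \eqref{eq:limit}.
\end{proof}

\section{Applications}\label{sec:applications}

Theorems \ref{thm:positive} and \ref{thm:negative}(i) show that $2<p_*(X)\le\bar p$ for every model $X$. If \eqref{Gp} fails, then \eqref{Rp} fails. By interpolation with $(\mathrm G_2)$, both then fail for all larger exponents as well, so that $p_*(X)\le p$. It remains to find models that satisfy \eqref{eq:anisotropy} with $\kappa$ fixed and $\eps$ arbitrarily small.

\subsection{Cayley graphs}
\begin{proof}[Proof of Theorem \ref{thm:graphs}]
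On $(G,S)$ we have $\Gamma=\frac12\sum_{s\in S}\pi(s)\pi(s)^{\mathsf T}$. For $S=S_\ell$ this gives $\Gamma^x=(1+\ell^2)I$ and $\Gamma^y=I$. Given $p>2$, Theorem \ref{thm:negative}(ii) applies as soon as $(1+\ell^2)^{-1}\le\eps(p,1)$.
\end{proof}

\subsection{Covering manifolds}
\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
Let $d=\dim M\ge3$. For a loop $c$ in $M$, let $\pi(c)\in\Z^8$ be the image of the associated deck transformation. For $\xi\in\R^8$, let $[\xi]\in H^1(M;\R)$ be the class with periods $\xi\cdot\pi(c)$.

Since $d\ge3$, there are disjoint embedded loops $c_1,\dots,c_4$ with $\pi(c_i)=e_i$. Choose disjoint tubular neighborhoods $V_i$ of them. Let $\psi\ge0$ be smooth, compactly supported in $\bigcup_iV_i$, and equal to $1$ on smaller tubes around the loops. For $\mu\ge1$ put
\[
\mathsf g_\mu=(1+\mu\psi)^{2/(d-2)}\mathsf g ,
\]
and let $\Gamma_\mu$ be the corresponding Albanese matrix. Harmonic forms minimize energy in their cohomology class, so
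\[
q_\mu(\xi):=\operatorname{vol}(M,\mathsf g_\mu)\,\xi\cdot\Gamma_\mu\xi
=\min_{\omega\in[\xi]}\int_M(1+\mu\psi)|\omega|_{\mathsf g}^2\,d\mathrm{vol}_{\mathsf g}.
\]
In the rest of the proof, constants do not depend on $\mu$.

Let $\xi=(\xi',0)$. Fixed representatives of a basis give $q_\mu(\xi)\lesssim\mu|\xi'|^2$. Conversely, every $\omega\in[\xi]$ has period $\xi_i'$ on $c_i$. Average this period over loops parallel to $c_i$ in the smaller tube, going around twice if the tube is not orientable. By the Cauchy--Schwarz inequality, $|\xi_i'|^2\lesssim\int_{V_i}\psi|\omega|_{\mathsf g}^2$. Hence
\[
q_\mu(\xi',0)\eqsim\mu|\xi'|^2 .
\]
Now let $\xi=(0,\xi'')$. The class $[\xi]$ has zero period on every $c_i$, so it restricts to zero on every $V_i$. It therefore has a representative that vanishes on the support of $\psi$. Choosing such representatives for a basis gives
\[
q_\mu(0,\xi'')\lesssim|\xi''|^2 .
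\]
Thus $\Gamma_\mu$ satisfies \eqref{eq:anisotropy} with $\lambda\eqsim\mu/\operatorname{vol}(M,\mathsf g_\mu)$, with $\kappa$ independent of $\mu$, and with $C/\mu$ in place of $\eps$. Given $p>2$, Theorem \ref{thm:negative}(ii) applies to $\mathsf g'=\mathsf g_\mu$ for all large $\mu$.
\end{proof}

\end{document}
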